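\documentclass[10pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The dispersive SQG equation]{Global existence for the inviscid dispersive SQG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textit{Abstract.}
We study the surface quasi-geostrophic equation on the plane, with the dispersive term $R_1\theta$ and without dissipation. Its linear waves decay only like $t^{-1/2}$, and the longest lifespan known for smooth localized data of size $\e$ was of order $\e^{-2}$, by a theorem of Jurja and Widmayer. Our first result is that these solutions are global, decay at the linear rate and scatter. The second is that every Schwartz datum generates a global solution once the dispersion parameter is large enough. The proof uses normal forms only in the directions where the dispersion degenerates, which stay away from the zeroes of the phase. The remaining interactions are controlled by local smoothing and a ghost weight.

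\tableofcontents

\section{Introduction}
\subsection{The general setting}
The inviscid dispersive surface quasi-geostrophic (SQG) equation for a real function $\theta(t,x)$, $x\in\R^2$, is
\begin{equation}\label{sqgA}
\p_t\theta+u\cdot\nabla\theta=AR_1\theta,\qquad u=(R_2\theta,-R_1\theta),\qquad \theta|_{t=0}=\theta_0 .
\end{equation}
Here $R_j=\p_j|D|^{-1}$ are the Riesz transforms and $A>0$. The equation says that the total temperature $Ax_2+\theta$ is transported by $u$. It therefore describes the SQG flow of \cite{CMT} near a uniform temperature gradient, see \cite{SS}. The other sign conventions in use are obtained through $\theta\to-\theta$ and $x\to-x$. Rescaling time and amplitude reduces \eqref{sqgA} to
\begin{equation}\label{sqg}
\p_t\theta-R_1\theta=Q(\theta,\theta),\qquad Q(g,h)=R_1g\,\p_2h-R_2g\,\p_1h,\qquad \theta|_{t=0}=\theta_0 .
\end{equation}

With dissipation, global regularity was proved by Kiselev and Nazarov \cite{KN} in the critical case, and by Cannone, Miao and Xue \cite{CMX} in the supercritical case for large $A$. Without dissipation, the available results for general small data concern bounded time intervals. The local theory gives the lifespan $\e^{-1}$ for data of size $\e$ in \eqref{sqg}. Elgindi and Widmayer \cite{EW} proved that the linear flow decays at the sharp rate $t^{-1/2}$, and reached $\e^{-4/3}$; see \cite{W} for data in $H^s$. Wan and Chen \cite{WC} solved \eqref{sqgA} on any interval $[0,T]$ when $A$ exceeds a threshold depending on $T$. The best result known to us is that of Jurja and Widmayer \cite{JW}, who obtained the lifespan $\e^{-2}$ for smooth localized data, both for \eqref{sqg} and for the stratified Boussinesq system. They explain that this is the limit of the standard energy estimate, and they leave the later behavior open.

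Global small solutions are known for the $\beta$-plane equation \cite{PW} and for the three-dimensional Euler--Coriolis system \cite{GPW,RT}. In both cases the linear decay rate is $t^{-1}$.

We prove here that small localized solutions of \eqref{sqg} are global. Our starting point is the way Saut and Xu \cite{SX} treat a Boussinesq system whose phases vanish. After a symmetrization, they integrate by parts in time only where the phase is not small, and estimate the rest by using the phase as a new variable. Partial normal forms of this kind also appear in \cite{DIPP,IP,JW}.

The rest of this section contains the heuristics and the statements. Section 2 collects the algebraic identities and the linear estimates, and Section 3 contains the energy estimate. The two theorems are proved in Sections 4 and 5.

\subsection{Heuristic analysis of the equation \eqref{sqg}}
The dispersion relation and the quadratic phase are
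\[
\Lambda(\xi)=\xi_1/|\xi|,\qquad \Phi(\xi,\eta)=-\Lambda(\xi)+\Lambda(\xi-\eta)+\Lambda(\eta).
\]
Rotating a triad of frequencies by $\pi$ changes the sign of $\Phi$. Every triad thus has a resonant orientation, and one cannot divide by $\Phi$ everywhere.

The slow decay, however, comes only from frequencies near $\{\xi_2=0\}$, where the Hessian of $\Lambda$ degenerates. For a localized linear wave one has
\begin{equation}\label{heur}
|\theta|\lesssim \e\, t^{-1/2}\jp{x_1}^{-1/2},\qquad |R_2\theta|\lesssim\e\, t^{-1}.
\end{equation}
On $\{\xi_2=0\}$ we have $\Lambda=\pm1$. Three such waves give $|\Phi|\ge1$, and one such wave acting on a much shorter wave gives $|\Phi|\approx1$. These interactions can be removed by a normal form.

In the energy estimate for a derivative $g$ of $\theta$, the worst terms left over have the size
\[
\int \e\,t^{-1/2}\jp{x_1}^{-1/2}\,|\jp D^{-1}R_2g|\,|g|\,dx
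\le \delta\int\frac{|\jp D^{-1}R_2g|^2}{\jp{x_1}}\,dx+\frac{\e^2}{\delta t}\|g\|_{L^2}^2 .
\]
Since $\p_{\xi_1}\Lambda=\xi_2^2/|\xi|^3\ge0$, all wave packets drift the same way along the $x_1$ axis. An increasing weight $w(x_1)$ in the energy therefore produces a signed term which absorbs the first integral on the right. The second term causes only a slow growth of the energy.

\subsection{The main results}
Let $S=x\cdot\nabla$, $\Omega=x_1\p_2-x_2\p_1$ and $Z^a=\p_1^{a_1}\p_2^{a_2}S^{a_3}$. We set
\[
\|g\|_{\cH^n}=\sum_{|a|\le n}\bigl(\|Z^ag\|_{L^2}+\|Z^ag\|_{\dot H^{-1/2}}\bigr),\qquad
\|g\|_Y=\|g\|_{\cH^N}+\|\Omega g\|_{\cH^N},\qquad N=300 .
\]
The norm $Y$ is finite on the Schwartz class.

\begin{theorem}\label{main}
There are $\e_0>0$ and $C$ with the following property. If $\|\theta_0\|_Y=\e\le\e_0$, then \eqref{sqg} has a unique solution $\theta\in C([0,\infty);H^N(\R^2))$. It satisfies
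\begin{gather*}
\|\theta(t)\|_{\cH^N}\le C\e\jp t^{1/500},\\
|Z^a\theta(t,x)|+|Z^au(t,x)|\le C\e\min\bigl\{\jp x^{-1},\jp t^{-1/2}\jp{x_1}^{-1/2}\bigr\},\qquad |a|\le150 .
\end{gather*}
Moreover there is $\theta_\infty\in H^{150}$ such that
\begin{equation}\label{scat}
\|\theta(t)-e^{tR_1}\theta_\infty\|_{H^{150}}\le C\e^2\jp t^{-3/5},\qquad t\ge0 .
\end{equation}
\end{theorem}

For data of any size we deduce the following.

\begin{theorem}\label{mainA}
Let $\|\theta_0\|_Y<\infty$ and $A\ge\|\theta_0\|_Y/\e_0$. Then \eqref{sqgA} has a unique solution $\theta\in C([0,\infty);H^N(\R^2))$, and
\[
\sup_{t\ge0}\|\theta(t)-e^{AtR_1}\theta_0\|_{H^{150}}\le CA^{-1}\|\theta_0\|_Y^2 .
\]
\end{theorem}

\begin{remark}
No symmetry or moment condition is imposed on $\theta_0$. The rate $t^{-1/2}$ is the sharp linear rate of \cite{EW}. Our norm differs from that of \cite{JW}, but both measure regularity along $\nabla$, $S$ and $\Omega$. The value of $N$ has not been optimized.
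\end{remark}

\subsection{Comments on the proofs}
We propagate a slowly growing energy with many copies of $S$, and a bounded norm of the profile with fractional angular regularity. This framework is due to Guo, Pausader and Widmayer \cite{GPW}, and was adapted to \eqref{sqg} in \cite{JW}. The null structure of $Q$ and the better decay away from $\xi_2=0$ are also used in \cite{JW}.

Two further ingredients take us beyond $\e^{-2}$. The first is the energy estimate of Proposition \ref{energy}, in which the slowly decaying part of the solution enters only through its square. It combines a partial normal form with a weight in the spirit of Kato's smoothing estimate \cite{Ka} and Alinhac's ghost weight \cite{Al}.

The second is the identity of Lemma \ref{nf}, which replaces the cut-offs in the phase used in \cite{SX}. It inverts $\Phi$ exactly in the degenerate directions, by a polynomial in $R_1$. As a result, the profile can be estimated in physical space, with a pointwise null form inequality of Klainerman's type \cite{Kl}.

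\section{Preliminaries}
\subsection{Definitions and notations}
We write $(\cdot|\cdot)$ for the $L^2$ product, $\|\cdot\|_r$ for the $L^r$ norm, and
\[
\jp x=(1+|x|^2)^{1/2},\qquad \rho=\jp{x_1}^{-1/2},\qquad U(t)=e^{tR_1},\qquad \cL=\p_t-R_1,\qquad \kappa=10^{-3}.
\]
Fix an even smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\lambda\in2^\Z$ let $P_{\le\lambda}=\chi(|D|/\lambda)$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$.

In polar coordinates $\xi=re_\phi$, $e_\phi=(\cos\phi,\sin\phi)$, the operators $R_1,R_2,\Omega,S$ act on Fourier transforms as $i\cos\phi$, $i\sin\phi$, $\p_\phi$, $-2-r\p_r$. Hence $Z^a$ commutes with $R_j$ and $U(t)$, and
\begin{equation}\label{comm}
\Omega U(t)=U(t)(\Omega-tR_2),\qquad S|D|^{-1}=|D|^{-1}(S+1).
\end{equation}
The operators $i\Omega$ and $i(S+1)$ are self-adjoint and commute. For $n\ge0$ and $0\le\sigma\le1$ we define
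\[
[f]_{n,\sigma}=\sup_\lambda\lambda^{-1/2}\bigl\|\jp\Omega^\sigma(\jp\lambda+|S+1|)^nP_\lambda f\bigr\|_2 .
\]
By H\"older's inequality this quantity is log-convex in $(n,\sigma)$. Let $\Pi$ denote any fixed polynomial in $R_1,R_2$. The commutator $[S,P_\lambda]$ is a radial multiplier of the same type as $P_\lambda$, so that for integer $n$
\begin{equation}\label{normprop}
[\Pi Z^af]_{n,\sigma}\lesssim[f]_{n+|a|,\sigma},\qquad
[f]_{n,\sigma}\sim\sum_{|a|\le n}\sup_\lambda\lambda^{-1/2}\|\jp\Omega^\sigma P_\lambda Z^af\|_2 .
\end{equation}
In particular $[f]_{N,0}\lesssim\|f\|_{\cH^N}$ and $[f]_{N,1}\lesssim\|f\|_Y$.

Since $SQ(g,h)=Q(Sg,h)+Q(g,Sh)-Q(g,h)$, a solution of \eqref{sqg} satisfies
\begin{equation}\label{Fa}
\cL Z^a\theta=F_a=\sum_{|b|+|c|\le|a|}C^a_{bc}\,Q(Z^b\theta,Z^c\theta).
\end{equation}
For $a\ne0$, the only terms with $|b|=|a|$ or $|c|=|a|$ are $Q(Z^a\theta,\theta)$ and $Q(\theta,Z^a\theta)$, each with coefficient one.

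\subsection{Analysis of the phase and of the nonlinearity}
\begin{lemma}\label{nf}
Define
\begin{align*}
3B(g,h)={}&R_1Q(g,h)-Q(R_1g,h)-Q(g,R_1h)+2R_1Q(R_1g,R_1h),\\
3K_0(g,h)={}&-Q(g,h)-2Q(R_1g,R_1h),\\
3K_1(g,h)={}&-Q(R_2^2g,h)-Q(g,R_2^2h)+2R_1Q(R_2^2g,R_1h)+2R_1Q(R_1g,R_2^2h).
\end{align*}
Then
\begin{equation}\label{nfid}
Q(g,h)=\cL B(g,h)-B(\cL g,h)-B(g,\cL h)+R_2^2K_0(g,h)+K_1(g,h).
\end{equation}
\end{lemma}

\begin{proof}
Put $z_0=-\Lambda(\xi)$, $z_1=\Lambda(\xi-\eta)$ and $z_2=\Lambda(\eta)$, so that $\Phi=z_0+z_1+z_2$. Expanding the products gives
\[
3=\Phi\,(\Phi-2z_0z_1z_2)+(1-z_0^2)(1-2z_1z_2)+(1-z_1^2)(1-2z_0z_2)+(1-z_2^2)(1-2z_0z_1).
\]
Multiply by $\mathfrak q/3$, where $\mathfrak q$ is the symbol of $Q$. The symbol of $B$ is $\mathfrak q\,(\Phi-2z_0z_1z_2)/(3i)$, and the first three terms on the right of \eqref{nfid} together have $i\Phi$ times this symbol. Since $1-\Lambda^2$ is the symbol of $-R_2^2$, the other products give $R_2^2K_0+K_1$.
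\end{proof}

\begin{lemma}\label{null}
We have $Q(g,h)=\p_2(R_1g\,h)-\p_1(R_2g\,h)$ and
\[
|Q(g,h)|\lesssim\jp x^{-1}\sum_{|a|,|b|\le1}\bigl||D|^{-1}Z^ag\bigr|\,|Z^bh| .
\]
\end{lemma}

\begin{proof}
The identity follows from $\p_2R_1=\p_1R_2$. With $\psi=|D|^{-1}g$ we have
\[
Q(g,h)=\p_1\psi\,\p_2h-\p_2\psi\,\p_1h=|x|^{-2}(S\psi\,\Omega h-\Omega\psi\,Sh).
\]
Use the first expression for $|x|\le1$. For $|x|\ge1$ use the second one, with $|\Omega h|\le|x||\nabla h|$ and \eqref{comm}.
\end{proof}

\subsection{Linear estimates}
We say that $f$ has \emph{unit frequency} if $\hat f$ is supported in $\{1/4\le|\xi|\le4\}$. For such $f$ put
\[
f^*(\phi)=\|\hat f(re_\phi)\|_{H^3_r},\qquad |f|_\sigma=\sum_{j\le3}\|\jp\Omega^\sigma S^jf\|_2 .
\]
Then $\|f^*\|_2\sim|f|_0$. Let $f_\ell$, $\ell\in\Z$, be the angular Fourier modes of $f$. Throughout this subsection $1/2<\sigma\le1$, so that $\|f^*\|_\infty\lesssim\sum_\ell|f_\ell|_0\lesssim|f|_\sigma$.

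\begin{lemma}\label{point}
If $f$ has unit frequency, then
\begin{align}
|U(t)f(x)|&\lesssim\min\{\jp x^{-1},\jp t^{-1/2}\rho\}\,|f|_\sigma,\label{pt1}\\
|t|\,\|R_2U(t)f\|_\infty&\lesssim\|f^*\|_\infty+\|U(t)\Omega f\|_\infty.\label{pt2}
\end{align}
\end{lemma}

\begin{proof}
Let $y=x\cdot e_\phi$ and $y'=dy/d\phi$. Then
\[
U(t)f(x)=\int_0^{2\pi}e^{it\cos\phi}F(y,\phi)\,d\phi,\qquad F(y,\phi)=\frac1{4\pi^2}\int e^{iry}\hat f(re_\phi)\,r\,dr .
\]
Integration by parts in $r$ gives $|F|+|\p_yF|\lesssim\jp y^{-3}f^*$ and $|\p_\phi F|\lesssim\jp y^{-3}(\Omega f)^*$. We also have
\begin{equation}\label{yint}
\int\jp y^{-2}d\phi\lesssim\jp x^{-1},\qquad\int\jp y^{-2}|y'|\,d\phi\lesssim1 .
\end{equation}
Consequently
\begin{equation}\label{pt0}
|U(t)f(x)|\lesssim\min\{\jp x^{-1}\|f^*\|_\infty,\ \jp x^{-1/2}|f|_0\}.
\end{equation}
Applied to $\nabla f$, this gives $|\Omega U(t)f|\lesssim\|f^*\|_\infty$, and \eqref{pt2} follows from \eqref{comm}.

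It remains to prove the second bound in \eqref{pt1} for $|t|\ge1$; say $t\ge1$. Set $L=t\jp{x_1}/(2\jp x)\le t/2$. The desired bound is then $(L\jp x)^{-1/2}|f|_\sigma$. It follows from \eqref{pt0} if $L\le\jp x$, and also for the sum of the modes $|\ell|>L$. We may therefore assume that $\jp x\le L$ and that $f$ has only modes $|\ell|\le L$.

For these modes, the phase $t\cos\phi+\ell\phi$ has first derivative at least $t/4$ in modulus where $|\sin\phi|\ge3/4$, and second derivative at least $t/2$ in modulus elsewhere. We apply van der Corput's lemma to each mode, bound the variation of the amplitude by \eqref{yint}, and sum in $\ell$. This gives
\[
\Bigl|\int e^{it\cos\phi}F\,d\phi\Bigr|+\Bigl|\int e^{it\cos\phi}\,y\cos\phi\,F\,d\phi\Bigr|\lesssim t^{-1/2}|f|_\sigma .
\]
One integration by parts, \eqref{yint} and $|\Omega f|_0\lesssim L^{1/2}|f|_\sigma$ give
\begin{align*}
\Bigl|\int e^{it\cos\phi}\,y'\sin\phi\,F\,d\phi\Bigr|
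&\le\frac1t\int\bigl(|yF|+|y'|^2|\p_yF|+|y'||\p_\phi F|\bigr)d\phi\\
&\lesssim t^{-1}\bigl(\jp x+\jp x^{1/2}L^{1/2}\bigr)|f|_\sigma\lesssim t^{-1/2}\jp{x_1}^{1/2}|f|_\sigma .
\end{align*}
Since $x_1=y\cos\phi-y'\sin\phi$, we conclude that $\jp{x_1}|U(t)f|\lesssim t^{-1/2}\jp{x_1}^{1/2}|f|_\sigma$.
\end{proof}

The group $U(t)$ commutes with dilations. For general $f$, the function $(P_\lambda f)(\cdot/\lambda)$ has unit frequency and
\begin{equation}\label{scale}
|(P_\lambda f)(\cdot/\lambda)|_s\lesssim c_\lambda[f]_{6,s}\quad(0\le s\le1),\qquad c_\lambda=\lambda^{3/2}\jp\lambda^{-3},\qquad\sum_\lambda(\lambda+\lambda^{-1})c_\lambda<\infty .
\end{equation}
Summing \eqref{pt1} over $\lambda$ we obtain
\begin{equation}\label{ptsum}
\begin{aligned}
|U(t)f|&\lesssim\min\{\jp x^{-1},\jp t^{-1/2}\rho\}\,[f]_{6,\sigma},\\
\bigl||D|^{-1}U(t)f\bigr|&\lesssim\min\{\jp x^{-1/2},\jp t^{-1/2}\rho\log(2+|t|)\}\,[f]_{6,\sigma}.
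\end{aligned}
\end{equation}
For the last bound, note that a frequency $\lambda\le1$ contributes at most $\rho\min\{\jp t^{-1/2}z^{1/2},\jp t^{-1/2},z^{-1/2}\}$, where $z=\lambda\jp{x_1}$. Applying Lemma \ref{point} to a radial function, we also get
\begin{equation}\label{kernel}
\|U(t)P_\lambda\|_{L^1\to L^\infty}\lesssim\lambda^2\jp t^{-1/2},\qquad
\|R_2U(t)P_\lambda\|_{L^1\to L^\infty}\lesssim\lambda^2\jp t^{-1}.
\end{equation}
The first of these is the estimate of \cite{EW}.

\begin{lemma}\label{stri}
For every interval $I$,
\begin{align}
\Bigl\|\int_IU(-t)P_\lambda F\,dt\Bigr\|_2&\lesssim\lambda^{1/2}\min\bigl\{\|F\|_{L^1_IL^{4/3}},\|F\|_{L^{8/7}_IL^{4/3}}\bigr\},\label{st1}\\
\Bigl\|\int_IU(-t)R_2P_\lambda F\,dt\Bigr\|_2&\lesssim\lambda^{1/2}\|F\|_{L^1_{x_1}L^2(I\times\R_{x_2})}.\label{st2}
\end{align}
Let $\mathfrak m(\phi)$ be real, with $\mathfrak m^2=\mathfrak n\sin\phi$, and let $V$ be the sum of $\|\mathfrak n\|_\infty$ and the total variation of $\mathfrak n$. If $f$ has unit frequency, then
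\begin{equation}\label{st3}
\int_I\|\mathfrak m(D)U(t)f\|_\infty dt\lesssim\bigl(V|I|\log(2+|I|)\bigr)^{1/2}\|f\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{st1} is Bernstein's inequality. By \eqref{kernel} and interpolation, $U(t)P_\lambda^2$ maps $L^{4/3}$ to $L^4$ with norm $O(\lambda|t|^{-1/4})$. The second bound follows by the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality.

For \eqref{st2} we argue as in \cite{KPV}. When $\xi_2\ne0$, the map $\xi_1\mapsto\Lambda(\xi)$ is increasing, with derivative $\xi_2^2/|\xi|^3$. Taking $\Lambda$ as a new variable and using Plancherel's theorem in $(t,x_2)$, we get
\[
\sup_{x_1}\|R_2|D|^{-1/2}U(t)f\|_{L^2_{t,x_2}}\lesssim\|f\|_2 .
\]
The dual inequality implies \eqref{st2}.

Finally, the kernel of $\mathfrak m(D)^2U(t)$ with a smooth radial cut-off to unit frequencies is $\int e^{it\cos\phi}\sin\phi\;\mathfrak n(\phi)\Gamma(x\cdot e_\phi)\,d\phi$, where $\Gamma$ is a Schwartz function. An integration by parts and \eqref{yint} bound it by $CV\jp t^{-1}$. By $TT^*$, the norm in $L^2_IL^\infty$ is at most $C(V\log(2+|I|))^{1/2}\|f\|_2$, which implies \eqref{st3}.
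\end{proof}

The next lemma shows that the second bound in \eqref{heur} holds on average as soon as $\sigma>1/2$.

\begin{lemma}\label{aver}
If $f$ has unit frequency and $T\ge2$, then $\int_T^{2T}\|R_2U(t)f\|_\infty dt\lesssim|f|_\sigma$.
\end{lemma}

\begin{proof}
Assume $|f|_\sigma=1$. If $g$ is the sum of the modes $|\ell|\le T^{1/2}$, then $|\Omega g|_\sigma\le T^{1/2}$. Hence \eqref{pt2} and \eqref{pt1} give $\|R_2U(t)g\|_\infty\lesssim1/T$.

Now let $g$ be the sum of the modes $L<|\ell|\le2L$, where $L=2^jT^{1/2}$ and $j\ge0$. Put $\delta=L/T$ and split $g=g_1+g_2$, with $\hat g_1=\chi(\sin\phi/\delta)\hat g$. Since $\delta^{-1}\le L$, we have
\[
\|g_1\|_2\lesssim L^{-\sigma},\qquad\|g_2^*\|_\infty\lesssim L^{1/2-\sigma},\qquad\|\Omega g_2\|_2\lesssim L^{1-\sigma}.
\]
To $g_1$ we apply \eqref{st3} with $\mathfrak m=\sin\phi\,1_{|\sin\phi|\le2\delta}$, for which $V\lesssim\delta$. To $g_2$ we apply \eqref{pt2}, and then \eqref{st3} with $\mathfrak m=1_{|\sin\phi|\ge\delta}$, for which $V\lesssim\delta^{-1}$. Thus
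\begin{align*}
\int_T^{2T}\|R_2U(t)g\|_\infty dt&\lesssim(\delta T\log T)^{1/2}L^{-\sigma}+L^{1/2-\sigma}+T^{-1}(\delta^{-1}T\log T)^{1/2}L^{1-\sigma}\\
&\lesssim L^{1/2-\sigma}(\log T)^{1/2}.
\end{align*}
The sum over $j$ is bounded uniformly in $T$.
\end{proof}

\subsection{A technical lemma on weighted spaces}
A positive function $m$ is an \emph{admissible weight} if $m(x+z)\le C\jp z^Cm(x)$. Products and powers of admissible weights are admissible. Let $(\chi_n)_{n\in\Z^2}$ be a partition of unity by translates of one test function, and set
\[
\|g\|_{H^s(m)}^2=\sum_nm(n)^2\|\chi_ng\|_{H^s}^2 .
\]
Then $\|g\|_{H^0(m)}\sim\|mg\|_2$ and $|(g|h)|\lesssim\|g\|_{H^s(m)}\|h\|_{H^{-s}(1/m)}$.

\begin{lemma}\label{wl}
Let $m,m'$ be admissible, and let $\mathfrak p$ be smooth with $|\nabla^j\mathfrak p(\xi)|\lesssim_j\jp\xi^{d-j}$ for all $j$.
\begin{enumerate}
\item[(i)] $\mathfrak p(D)$ is bounded from $H^s(m)$ to $H^{s-d}(m)$.
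\item[(ii)] If $k\in\Z$ and $|\nabla^j\gamma|\le m'$ for $j\le|k|$, then $\|\gamma g\|_{H^k(m)}\lesssim\|g\|_{H^k(mm')}$.
\item[(iii)] If $d\in\{0,-1\}$ and $|\nabla^j\gamma|\le m'$ for $j\le5$, then $\|[\gamma,\mathfrak p(D)]g\|_{H^0(m)}\lesssim\|g\|_{H^{d-1}(mm')}$.
\end{enumerate}
The bounds depend on the weights only through their admissibility constants.
\end{lemma}

\begin{proof}
Statement (ii) holds for each $\chi_ng$ separately. Write $\mathfrak p=\mathfrak p_0+\mathfrak p_1$, where $\mathfrak p_0$ is a symbol of order $d$ with compactly supported kernel and $\mathfrak p_1$ is a Schwartz function. We have $\|\chi_n\mathfrak p_1(D)\chi_{n'}g\|_{H^{s'}}\lesssim\jp{n-n'}^{-j}\|\chi_{n'}g\|_{H^s}$ for all $s,s',j$. So $\mathfrak p_1(D)$ maps $H^s(m)$ to every $H^{s'}(m)$, which together with (ii) settles its contribution to (i) and (iii).

For $\mathfrak p_0$ only boundedly many $n'$ interact with each $n$. It therefore suffices to prove the unweighted bounds, with $\gamma$ supported in a ball of fixed radius. Then (i) is clear. Statement (iii) follows from Young's inequality, since $|\mathfrak p_0(\xi)-\mathfrak p_0(\eta)|\lesssim\jp{\xi-\eta}^3\jp\eta^{d-1}$ and $\|\jp\xi^3\hat\gamma\|_1\lesssim\|\gamma\|_{H^5}$.
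\end{proof}

Applying (i) to $g=\jp D^{-2}g-\nabla\cdot\jp D^{-2}\nabla g$ yields two more facts. First, $\|g\|_{H^{s+1}(m)}\lesssim\|g\|_{H^s(m)}+\|\nabla g\|_{H^s(m)}$. Second, every $g\in H^{-1}(m)$ can be written $g_0+\nabla\cdot g_1$ with $\|mg_0\|_2+\|mg_1\|_2\lesssim\|g\|_{H^{-1}(m)}$.

\section{Symmetrization and the energy estimate}
In this section $T\ge0$ is fixed and $\tau=2+T$. All constants are independent of $T$.

\subsection{The weighted energy}
Let $\omega(y)=\int_0^y\jp z^{-1}\jp{z/\tau}^{-1}dz$. Then
\[
|\omega|\le\log\tau+C,\qquad|\omega(y+z)-\omega(y)|\le2\log\jp z+C,\qquad|\omega(y)-\omega(sy)|\le\log(1/s)\quad(0<s\le1).
\]
Choose a nonnegative Schwartz function $\psi$ on $\R$, of integral one, with $\hat\psi$ supported in $[-1,1]$. We define $w=\psi*e^{\kappa\omega}$, viewed as a function of $x_1$, and $\mu=w^{1/2}$.

Convolution with $\psi$ preserves the size of an admissible weight. Hence $w\sim e^{\kappa\omega}$ and $w'\sim\omega'w$. Both are admissible uniformly in $T$, and
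\begin{equation}\label{wprop}
\tau^{-\kappa}\lesssim w\lesssim\tau^\kappa,\qquad|w^{(j)}|\lesssim_jw,\qquad w\rho^2\lesssim w'+\tau^{-1}w .
\end{equation}

\begin{lemma}\label{mono}
There is a dyadic number $M\ge16$, independent of $T$, such that every real $g\in L^2$ with spectrum in $\{|\xi|\ge M/2\}$ satisfies
\[
2\int w\,g\,R_1g\,dx\le-\frac12\int w'\,\bigl|R_2|D|^{-1/2}g\bigr|^2dx .
\]
\end{lemma}

\begin{proof}
Let $v=R_2|D|^{-1/2}g$. The left side equals $([w,R_1]g|g)$. If $\xi=\eta+(k,0)$, then
\[
\Lambda(\xi)-\Lambda(\eta)=k\,\eta_2^2\int_0^1|\eta+(sk,0)|^{-3}ds=k\,\frac{\xi_2}{|\xi|^{3/2}}\,\frac{\eta_2}{|\eta|^{3/2}}\,\bigl(1+e(k,\eta)\bigr),
\]
where $e=|\xi|^{3/2}|\eta|^{3/2}\int_0^1|\eta+(sk,0)|^{-3}ds-1$. In view of the supports of $\hat w$ and $\hat g$, we may multiply $e$ by $\chi(k)(1-\chi(4|\eta|/M))$. After this, $|\p_k^i\nabla_\eta^je|\lesssim|\eta|^{-1-j}$ for all $i,j$. A dyadic decomposition in $\eta$ shows that every moment of $|\check e|$ is $O(M^{-1})$, where $\check e(y,z)$, $(y,z)\in\R\times\R^2$, is the inverse Fourier transform of $e$. By Plancherel's theorem,
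\[
([w,R_1]g|g)=-\int w'v^2dx-\iiint\check e(y,z)\,w'(x_1-y)\,v(x-z)\,v(x)\,dy\,dz\,dx .
\]
Since $w'$ is admissible, the last term is at most $CM^{-1}\int w'v^2$ in modulus. We take $M$ large.
\end{proof}

Lemma \ref{mono} does not cover low frequencies, and there we rescale the weight. Write $P_\le=P_{\le M}$ and $P_>=1-P_\le$. For $\lambda\le M$ let $w_\lambda=w(\lambda x_1/M)$ and $\rho_\lambda=\jp{\lambda x_1/M}^{-1/2}$. Then
\begin{equation}\label{wlam}
\lambda^\kappa\lesssim w_\lambda/w\lesssim\lambda^{-\kappa},\qquad\rho\le\rho_\lambda .
\end{equation}
By scaling, a multiplier $\mathfrak p(D/\lambda)$ with $\mathfrak p\in C_c^\infty$ is bounded on $L^2(w_\lambda\rho_\lambda^jdx)$, $j\in\{0,\pm2\}$, uniformly in $\lambda$. Define
\begin{align*}
E(g,h)&=\int w\,P_>g\,P_>h+\sum_{\lambda\le M}\lambda^{-1}\int w_\lambda\,P_\lambda g\,P_\lambda h,\qquad E(g)=E(g,g),\\
G(g)&=\int w\rho^2\bigl|R_2|D|^{-1/2}P_>g\bigr|^2+\sum_{\lambda\le M}\lambda^{-1}\int w_\lambda\rho_\lambda^2\,|R_2P_\lambda g|^2 .
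\end{align*}
We use \eqref{wprop}, and apply Lemma \ref{mono} to $P_>g$ and to each $(P_\lambda g)(M\cdot/\lambda)$. For some $c>0$ we get
\begin{equation}\label{Elin}
\tau^{-\kappa}\|g\|_{\cH^0}^2\lesssim E(g)\lesssim\tau^\kappa\|g\|_{\cH^0}^2,\qquad 2E(R_1g,g)\le-cG(g)+C\tau^{-1}E(g).
\end{equation}
Lemma \ref{wl}(i), \eqref{wlam} and the convergence of $\sum_{\lambda\le M}\lambda^{(1-\kappa)/2}$ give
\begin{equation}\label{control}
\|g\|_{H^0(\mu)}+\|R_jg\|_{H^0(\mu)}\lesssim E(g)^{1/2},\qquad
\|R_2g\|_{H^{-1}(\mu\rho)}+\|\p_2g\|_{H^{-2}(\mu\rho)}\lesssim G(g)^{1/2}.
\end{equation}

\subsection{Main proposition on the energy}
For a solution $\theta$ we put
\[
\alpha(t)=\sum_{|a|\le154}\bigl(\|R_2Z^a\theta(t)\|_\infty+\|\p_2Z^a\theta(t)\|_\infty\bigr).
\]

\begin{proposition}\label{energy}
There are $\delta_0>0$ and $C$ such that the following holds. Let $\theta\in\bigcap_nC([0,T];\cH^n)$ solve \eqref{sqg}, and assume that for some $\delta\le\delta_0$
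\begin{equation}\label{hyp}
|Z^a\theta|+|R_1Z^a\theta|+|R_2Z^a\theta|\le\delta\jp t^{-1/2}\rho,\qquad|a|\le154,\quad0\le t\le T .
\end{equation}
Then
\[
\|\theta(T)\|_{\cH^N}\le C(2+T)^{\kappa+C\delta^2}\exp\Bigl(C\int_0^T\alpha(t)\,dt\Bigr)\|\theta_0\|_{\cH^N}.
\]
\end{proposition}

\subsection{Proof of Proposition \ref{energy}}
Put
\[
E=\sum_{|a|\le N}E(Z^a\theta),\qquad G=\sum_{|a|\le N}G(Z^a\theta),\qquad\nu=\delta\jp t^{-1/2},\qquad\cA=\alpha\sqrt E+\nu\sqrt G .
\]
We call a quantity \emph{acceptable} if it is $O(\cA\sqrt E+\nu^2E)$. By \eqref{Fa} and \eqref{Elin},
\begin{equation}\label{dE}
\frac{dE}{dt}+cG\le C\tau^{-1}E+2\sum_{|a|\le N}E(F_a,Z^a\theta).
\end{equation}
Fix $a$ and write $g=Z^a\theta$. In a term $Q(p,q)=R_1p\,\p_2q-R_2p\,\p_1q$ of $F_a$ we have $p=Z^b\theta$ and $q=Z^c\theta$, with $\min\{|b|,|c|\}\le150$.

\medskip
\textbf{Step 1. Product estimates.}
Let $k\in\{-2,-1,0\}$. By \eqref{control} and the remark after Lemma \ref{wl},
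\begin{equation}\label{control2}
\|R_2p\|_{H^k(\mu\rho)}\lesssim\sqrt G\ \text{ if }|b|+k\le N-1,\qquad
\|\p_2q\|_{H^k(\mu\rho)}\lesssim\sqrt G\ \text{ if }|c|+k\le N-2 .
\end{equation}
We now apply Lemma \ref{wl}(ii), with $\gamma$ the factor of low order. If $|b|\le150$, then
\begin{equation}\label{pr1}
\begin{aligned}
\|R_1p\,\p_2q\|_{H^k(\mu)}&\lesssim\nu\sqrt G&&\text{if }|c|+k\le N-2,\\
\|R_2p\,\p_1q\|_{H^k(\mu)}&\lesssim\alpha\sqrt E&&\text{if }|c|+k\le N-1 .
\end{aligned}
\end{equation}
If $|c|\le150$, then
\begin{equation}\label{pr2}
\begin{aligned}
\|R_1p\,\p_2q\|_{H^0(\mu)}&\lesssim\alpha\sqrt E,\\
\|R_2p\,\p_1q\|_{H^k(\mu)}&\lesssim\nu\sqrt G&&\text{if }|b|+k\le N-1 .
\end{aligned}
\end{equation}
In particular $\|F_a\|_{H^{-2}(\mu)}\lesssim\cA$. In the same way, in both cases,
\begin{equation}\label{pr3}
\|R_1p\;q\|_{H^0(\mu/\rho)}\lesssim\nu\sqrt E,\qquad\|R_2p\;q\|_{H^{-1}(\mu)}\lesssim\cA .
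\end{equation}
Finally let $D_t=\p_t+u\cdot\nabla$. Bounding each factor of low order by $\nu$, we get
\begin{equation}\label{Dt}
\|(D_t-R_1)Z^a\theta\|_{H^0(\mu)}=\|F_a-Q(\theta,Z^a\theta)\|_{H^0(\mu)}\lesssim\nu\sqrt E,\qquad|a|\le N .
\end{equation}

\medskip
\textbf{Step 2. Low frequencies.}
We use the divergence form in Lemma \ref{null}. As $w_\lambda$ does not depend on $x_2$,
\[
\int w_\lambda P_\lambda Q(p,q)\,P_\lambda g=-\int w_\lambda P_\lambda(R_1p\;q)\,\p_2P_\lambda g-\int w_\lambda\,\p_1P_\lambda(R_2p\;q)\,P_\lambda g .
\]
Denote for a moment by $\|\cdot\|$ the norm of $L^2(w_\lambda dx)$. From \eqref{wlam}, \eqref{pr3} and $\p_2=|D|R_2$ we have
\begin{align*}
\|\rho_\lambda^{-1}P_\lambda(R_1p\;q)\|&\lesssim\lambda^{-\kappa/2}\nu\sqrt E,&\|\rho_\lambda\p_2P_\lambda g\|&\lesssim\lambda^{3/2}\sqrt G,\\
\|\p_1P_\lambda(R_2p\;q)\|&\lesssim\lambda^{1-\kappa/2}\cA,&\|P_\lambda g\|&\lesssim\lambda^{1/2}\sqrt E .
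\end{align*}
For the third bound we wrote $R_2p\;q=g_0+\nabla\cdot g_1$ as after Lemma \ref{wl}. The frequency $\lambda$ thus contributes $O(\lambda^{(1-\kappa)/2}\cA\sqrt E)$ to $E(F_a,g)$, and the sum over $\lambda\le M$ is acceptable.

\medskip
\textbf{Step 3. Reduction of the high frequency part.}
We have
\[
\int wP_>F_a\,P_>g=\int wF_a\,g-\int wF_a\,P_\le g-\int wP_\le F_a\,P_>g .
\]
The last two integrals are $O(\|F_a\|_{H^{-2}(\mu)}\sqrt E)$, hence acceptable. In the first one we use \eqref{pr1} and \eqref{pr2} with $k=0$. The terms which they do not cover are constant multiples of
\[
I=\int w\,Q(\theta,g)\,g,\qquad II=\int w\,\p_1\theta\,R_2g\;g,\qquad III=\int w\,R_1p\;h\,g .
\]
In $III$ we have $p=Z^b\theta$ with $|b|\le1$, and $h=\p_2Z^c\theta$ with $|c|=N-1$.

\medskip
\textbf{Step 4. Symmetrization of $I$ and $II$.}
Since $\nabla\cdot u=0$, we have $I=\frac12\int w'R_2\theta\,g^2=O(\alpha E)$.

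For $II$ put $\gamma=w\p_1\theta$. Then $|\nabla^j\gamma|\lesssim\nu w\rho$ for $j\le5$, and $|\p_2\gamma|\lesssim\alpha w$. Write $R_2=P_\le R_2+J\p_2$, where $J=|D|^{-1}P_>$ is self-adjoint with a smooth symbol of order $-1$. By \eqref{control}, $(\gamma P_\le R_2g|g)=O(\nu\sqrt{GE})$. Averaging $\gamma J\p_2$ with its adjoint gives
\[
2(\gamma J\p_2g|g)=([\gamma,J]\p_2g|g)-((\p_2\gamma)g|Jg).
\]
By Lemma \ref{wl}(iii), the first term is $O(\nu\|\p_2g\|_{H^{-2}(\mu\rho)}\sqrt E)=O(\nu\sqrt{GE})$. The second is $O(\alpha E)$. So $II$ is acceptable.

\medskip
\textbf{Step 5. A normal form for $III$.}
We compute $\frac d{dt}\int wphg=\int D_t(wphg)$. We have $|D_tw|=|w'R_2\theta|\lesssim\alpha w$, and $|(D_t-R_1)p|\lesssim\nu^2$ by \eqref{hyp}. The estimate \eqref{Dt} applies to both $g$ and $h$. With $\gamma=wp$, and since $R_1$ is skew-adjoint, we obtain
\[
\frac d{dt}\int w\,p\,h\,g=III+([\gamma,R_1]h|g)+O\bigl((\alpha+\nu^2)E\bigr).
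\]
Again $|\nabla^j\gamma|\lesssim\nu w\rho$ for $j\le5$. Using $R_1h=\p_1R_2Z^c\theta$, we split
\[
([\gamma,R_1]h|g)=([\gamma,R_1P_>]h|g)+(\gamma\,\p_1P_\le R_2Z^c\theta|g)+(\gamma h|P_\le R_1g).
\]
By \eqref{control2}, $\|h\|_{H^{-1}(\mu\rho)}+\|R_2Z^c\theta\|_{H^0(\mu\rho)}\lesssim\sqrt G$. By \eqref{control}, $\|P_\le R_1g\|_{H^1(\mu)}\lesssim\sqrt E$. Lemma \ref{wl} then bounds each of the three terms by $C\nu\sqrt{GE}$. Thus $III-\frac d{dt}\int wphg$ is acceptable, and $|\int wphg|\lesssim\delta E$.

\medskip
\textbf{Step 6. Conclusion.}
Subtract from $E$ the appropriate multiples of the finitely many integrals $\int wphg$, and call the result $\widetilde E$. If $\delta_0$ is small, then $\widetilde E\sim E$, and \eqref{dE} becomes
\[
\frac{d\widetilde E}{dt}+cG\le C(\tau^{-1}+\alpha+\nu^2)E+C\nu\sqrt{GE}\le C'(\tau^{-1}+\alpha+\nu^2)\widetilde E+cG .
\]
Gronwall's inequality and the first part of \eqref{Elin} complete the proof. \qed

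\section{The proof of Theorem \ref{main}}
\subsection{Ansatz for the continuity argument}
We use the classical local theory, which is not affected by the skew-adjoint term $R_1\theta$; see \cite{CMT,EW}. For an integer $k\ge3$ and $\theta_0\in H^k$ there is a unique maximal solution in $C([0,T^*);H^k)$, and $T^*=\infty$ if its $H^3$ norm stays bounded on bounded time intervals.

Until the last paragraph of this section we assume that $\theta_0$ and $\Omega\theta_0$ belong to every $\cH^n$. This regularity persists, for the following reasons.

The equation is invariant under $\theta\mapsto s^{-1}\theta(t,sx)$. Standard $H^k$ estimates for difference quotients in $s$ give, by induction on $j$, that $S^j\theta\in C([0,T^*);H^k)$ for all $j$ and $k$. Since $F_a$ is the divergence of an $L^2$ field, it follows that $\theta\in C^1([0,T^*);\cH^n)$ for all $n$. In particular $|D|^{-1}Z^b\theta$ is bounded, so $\||x|F_a\|_2$ is locally bounded in time by Lemma \ref{null}. By \eqref{comm}, the profile
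\[
f(t)=U(-t)\theta(t),\qquad\p_tZ^af=U(-t)F_a,
\]
is therefore continuous for each norm $[\,\cdot\,]_{n,1}$.

Let $\e_1=C_0\e\le1$, where $C_0$ is a large constant to be chosen. Our ansatz is that, on an interval $[0,T_0]$ with $T_0<T^*$,
\begin{equation}\label{ansatz}
\|\theta(t)\|_{\cH^{300}}\le\e_1(2+t)^{2\kappa},\qquad[f(t)]_{160,\,3/5}\le\e_1 .
\end{equation}

\subsection{The a priori estimates}
\begin{proposition}\label{disp}
Assume \eqref{ansatz}. Let $0\le t\le t'\le T_0$ with $t'-t\le\tau:=2+t$. Then, with constants independent of $C_0$ and $T_0$,
\begin{align}
[f(t')-f(t)]_{160,\,0}&\lesssim\e_1^2\,\tau^{-9/8+10\kappa}(t'-t)^{1/2},\label{inc0}\\
[f(t')-f(t)]_{160,\,3/5}&\lesssim\e_1^2\,\tau^{-1/40+10\kappa},\label{inc1}\\
\int_0^t\alpha(s)\,ds&\lesssim\e_1\log(2+t).\label{alpha}
\end{align}
\end{proposition}

\begin{proof}
Interpolating the two bounds in \eqref{ansatz}, with weights $1/10$ and $9/10$, gives
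\begin{equation}\label{interp}
[f(t)]_{174,\,0.54}\lesssim\e_1\tau^{2\kappa}.
\end{equation}
We write $\lessapprox$ for an inequality in which powers of $\log\tau$ and the factors $\tau^{2\kappa}$ coming from \eqref{interp} are omitted. No estimate below contains more than four such factors, so the omitted quantity is always $O(\tau^{10\kappa})$.

Let $\cG_n$ be the class of fixed linear combinations of the functions $\Pi Z^a\theta$ with $|a|\le n$. It is stable under $R_1$ and $R_2$, and $\p_1,\p_2,S$ map it into $\cG_{n+1}$.

\medskip
\textbf{Step 1. Pointwise bounds.}
By \eqref{ptsum}, \eqref{normprop} and \eqref{interp}, every $g\in\cG_{168}$ satisfies
\begin{equation}\label{P1}
|g|\lessapprox\e_1\min\{\jp x^{-1},\tau^{-1/2}\rho\},\qquad
\bigl||D|^{-1}g\bigr|\lessapprox\e_1\min\{\jp x^{-1/2},\tau^{-1/2}\rho\}.
\end{equation}
For $g,h\in\cG_{167}$, Lemma \ref{null} then gives
\begin{equation}\label{Q1}
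|Q(g,h)|\lessapprox\e_1^2\min\bigl\{\tau^{-1}\rho^2\jp x^{-1},\ \tau^{-1/2}\rho\jp x^{-2},\ \jp x^{-5/2}\bigr\}.
\end{equation}
On a dyadic shell $\jp x\sim X$, the $L^1$ norm of this minimum is $O(\min\{\tau^{-1}\log2X,\,X^{-1/2}\})$. Hence
\begin{equation}\label{L1}
\|Q(g,h)\|_1\lessapprox\e_1^2\tau^{-1}.
\end{equation}

Let now $g=\Pi Z^a\theta$ with $|a|\le163$, and apply Duhamel's formula. For the free term we use \eqref{pt2}, Bernstein's inequality, \eqref{scale} and $[\theta_0]_{N,1}\lesssim\e$. For the integral we use \eqref{kernel} and \eqref{L1}. This gives
\[
\|R_2P_\lambda g(t)\|_\infty\lesssim c_\lambda\,\e\,\tau^{-1}+\lambda^2\jp\lambda^{-4}\int_0^t\jp{t-s}^{-1}\|F_a(s)\|_{W^{4,1}}ds\lessapprox c_\lambda\e_1\tau^{-1}.
\]
Summing over $\lambda$, we find
\[
\|R_2g\|_\infty+\|\p_2g\|_\infty+\||D|^{-1}R_2g\|_\infty\lessapprox\e_1\tau^{-1},\qquad g\in\cG_{163}.
\]
We combine this with \eqref{P1}, first in the definition of $Q$ and then in Lemma \ref{null}. For $g,h\in\cG_{162}$ we obtain
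\begin{equation}\label{Q2}
|Q(g,h)|\lessapprox\e_1^2\tau^{-3/2}\rho,\qquad|Q(R_2g,h)|+|Q(g,R_2h)|\lessapprox\e_1^2\tau^{-3/2}\rho\jp x^{-1}.
\end{equation}

\medskip
\textbf{Step 2. Norms of the quadratic terms.}
Let $g,h\in\cG_{162}$. We integrate \eqref{P1}, \eqref{Q1} and \eqref{Q2} on the shell $\jp x\sim X$ and sum over dyadic $X\ge1$. The results are listed below, in the sense of $\lessapprox$ and without the factor $\e_1^2$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{quantity}&\text{bound on the shell}&\text{total}\\\hline
\|Q(g,h)\|_2&\min\{\tau^{-3/2}X^{1/2}\log2X,\ \tau^{-1}X^{-1/2}\}&\tau^{-5/4}\\
\|Q(g,h)\|_{L^1_{x_1}L^2_{x_2}}&\min\{\tau^{-3/2}X,\ \tau^{-1}X^{-1/2}\log2X\}&\tau^{-7/6}\\
\||x|Q(g,h)\|_2+\|g\|_4^2&\min\{\tau^{-1}X^{1/2},\ \tau^{-1/2}X^{-1/2}\log2X\}&\tau^{-3/4}\\
\|Q(R_2g,h)\|_{4/3}+\|Q(g,R_2h)\|_{4/3}&\min\{\tau^{-3/2},\ X^{-1}\}&\tau^{-3/2}
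\end{array}
\]
Interpolating the first line with \eqref{L1} gives
\begin{equation}\label{L43}
\|Q(g,h)\|_{4/3}\lessapprox\e_1^2\tau^{-9/8}.
\end{equation}
The pointwise majorants are uniform on $I=[t,t']$. So the second line also gives
\begin{equation}\label{mixed}
\|Q(g,h)\|_{L^1_{x_1}L^2(I\times\R_{x_2})}\lessapprox\e_1^2\tau^{-7/6}|I|^{1/2}.
\end{equation}

\medskip
\textbf{Step 3. Proof of \eqref{inc0}.}
By \eqref{normprop} and \eqref{Fa}, it suffices to show that
\begin{equation}\label{goal}
\lambda^{-1/2}\Bigl\|\int_IU(-s)P_\lambda Q(g,h)\,ds\Bigr\|_2\lessapprox\e_1^2\tau^{-9/8}|I|^{1/2}
\end{equation}
for $g=Z^b\theta$ and $h=Z^c\theta$ with $|b|,|c|\le160$. If $|I|\le1$, this follows from \eqref{st1} and \eqref{L43}. If $1\le|I|\le\tau$, we insert \eqref{nfid} and estimate its terms in turn. Riesz transforms standing outside $Q$ are discarded in $L^2$.

\emph{(1) The term $\cL B(g,h)$.} Its integral is the increment of $U(-s)P_\lambda B(g,h)$ over $I$. By Bernstein's inequality and \eqref{L43}, it contributes $\e_1^2\tau^{-9/8}$.

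\emph{(2) The cubic terms $B(F_b,h)$ and $B(g,F_c)$.} For $i,j\in\{0,1\}$, the first and third lines of the table give
\[
\|Q(R_1^iF_b,R_1^jh)\|_{4/3}+\|Q(R_1^ig,R_1^jF_c)\|_{4/3}\lesssim\|F_b\|_2\|\nabla h\|_4+\|g\|_4\|\nabla F_c\|_2\lessapprox\e_1^3\tau^{-13/8}.
\]
By the first bound in \eqref{st1}, the contribution is $\e_1^3\tau^{-13/8}|I|$.

\emph{(3) The term $R_2^2K_0(g,h)$.} By \eqref{st2} and \eqref{mixed}, it contributes $\e_1^2\tau^{-7/6}|I|^{1/2}$.

\emph{(4) The term $K_1(g,h)$.} By the second bound in \eqref{st1} and the last line of the table, it contributes $\e_1^2\tau^{-3/2}|I|^{7/8}$.

Since $1\le|I|\le\tau$, each of these four quantities is at most $\e_1^2\tau^{-9/8}|I|^{1/2}$. This proves \eqref{goal}.

\medskip
\textbf{Step 4. Proof of \eqref{inc1}.}
Let $|a|\le160$ and $v(s)=P_\lambda Z^a(f(s)-f(t))$. By \eqref{comm} and an integration by parts in $s$,
\[
\Omega v(t')=\int_IU(-s)P_\lambda\Omega F_a\,ds+R_2\Bigl(t'v(t')-\int_Iv(s)\,ds\Bigr).
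\]
By Step 3, the second term has $L^2$ norm $\lessapprox\lambda^{1/2}\e_1^2\tau^{3/8}$. For the first one, we write $\Omega F_a=\p_2(x_1F_a)-\p_1(x_2F_a)$ if $\lambda\le1$, and use $|\Omega F_a|\le|x||\nabla F_a|$ if $\lambda\ge1$. The third line of the table gives $\|P_\lambda\Omega F_a\|_2\lessapprox\lambda^{1/2}\e_1^2\tau^{-3/4}$. Therefore
\[
[f(t')-f(t)]_{160,1}\lessapprox\e_1^2\tau^{3/8},\qquad[f(t')-f(t)]_{160,0}\lessapprox\e_1^2\tau^{-5/8}.
\]
Interpolation yields \eqref{inc1}, because $3/5-5/8=-1/40$.

\medskip
\textbf{Step 5. Proof of \eqref{alpha}.}
For a function $v$ put
\[
\alpha_s(v)=\sum_{|a|\le154}\sum_\lambda\jp\lambda\,\|R_2U(s)P_\lambda Z^av\|_\infty,
\]
so that $\alpha(s)\lesssim\alpha_s(f(s))$. By \eqref{scale}, Bernstein's inequality and \eqref{st3} with $\mathfrak m=\sin\phi$, we have for every interval $I'$
\begin{equation}\label{as}
\alpha_s(v)\lesssim[v]_{160,0},\qquad\int_{I'}\alpha_s(v)\,ds\lesssim\bigl(|I'|\log(2+|I'|)\bigr)^{1/2}[v]_{160,0}.
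\end{equation}
The first bound covers $s\le2$. It remains to show that $\int_I\alpha\lesssim\e_1$ when $I=[t,t']$ and $2\le t\le t'\le2t$.

Divide $I$ into $2^j$ equal intervals, and let $f_j(s)$ be the value of $f$ at the left end of the interval containing $s$. Choose $n$ with $2^n\sim\tau$ and write
\[
f(s)=f(t)+\sum_{j=1}^n\bigl(f_j(s)-f_{j-1}(s)\bigr)+\bigl(f(s)-f_n(s)\bigr).
\]
Lemma \ref{aver}, \eqref{scale} and \eqref{ansatz} give $\int_I\alpha_s(f(t))\,ds\lesssim[f(t)]_{160,3/5}\le\e_1$, with no loss.

On an interval $I'$ of generation $j$, the function $f_j-f_{j-1}$ does not depend on $s$. By Step 3 its norm $[\,\cdot\,]_{160,0}$ is $\lessapprox\e_1^2\tau^{-9/8}|I'|^{1/2}$, so by \eqref{as} it contributes $\e_1^2\tau^{-9/8}|I'|$. The sum over all $I'$ and $j\le n$ is $\lessapprox\e_1^2\tau^{-1/8}$.

Finally $[f(s)-f_n(s)]_{160,0}\lessapprox\e_1^2\tau^{-9/8}$, which gives the same total. As $10\kappa<1/8$, we conclude that $\int_I\alpha\lesssim\e_1$.
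\end{proof}

\subsection{End of the proof}
Summing \eqref{inc1} over the intervals $[2^j-2,2^{j+1}-2]\cap[0,t]$, $j\ge1$, we get
\[
[f(t)]_{160,\,3/5}\le C\e+C\e_1^2 .
\]
By \eqref{ptsum} and the second bound in \eqref{ansatz}, the hypothesis \eqref{hyp} holds with $\delta=C\e_1$. For $\e_1$ small, Proposition \ref{energy} with $T=t$ and \eqref{alpha} give
\[
\|\theta(t)\|_{\cH^N}\le C\e(2+t)^{\kappa+C\e_1}.
\]
The constants do not depend on $C_0$. We choose $C_0$ large and then $\e_0$ small. Both bounds in \eqref{ansatz} then hold at $t=0$, and are improved by a factor $1/2$ on $[0,T_0]$. By continuity they hold on $[0,T^*)$, and so $T^*=\infty$.

The pointwise estimates of the theorem follow from \eqref{ptsum}. Since $\|v\|_{H^{150}}\lesssim[v]_{160,0}$ and $5/8-10\kappa>3/5$, summing \eqref{inc0} shows that
\[
\|f(t')-f(t)\|_{H^{150}}\lesssim\e^2\jp t^{-3/5}\qquad\text{for all }t'\ge t .
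\]
This gives \eqref{scat}, with $\theta_\infty=\lim_{t\to\infty}f(t)$.

For general data we use the approximations
\[
\theta_0^n(x)=\frac n{\|\chi\|_1}\int\chi(ns)\,(P_{\le n}\theta_0)(e^sx)\,ds,\qquad n\in2^{\mathbb N}.
\]
They have the extra regularity assumed above, satisfy $\|\theta_0^n\|_Y\lesssim\e$, and converge to $\theta_0$ in $H^N$. After decreasing $\e_0$, the corresponding solutions $\theta^n$ obey all our bounds uniformly in $n$. Moreover
\[
\frac d{dt}\|\theta^n-\theta\|_2^2\lesssim\|\nabla\theta^n\|_\infty\|\theta^n-\theta\|_2^2\qquad\text{on }[0,T^*).
\]
Hence $\theta^n(t)\to\theta(t)$ in $L^2$, the bounds pass to the limit, and again $T^*=\infty$. \qed

\section{The proof of Theorem \ref{mainA}}
A function $\theta$ solves \eqref{sqgA} if and only if $\tilde\theta(t,x)=A^{-1}\theta(t/A,x)$ solves \eqref{sqg} with datum $\theta_0/A$. This datum has norm $\e=\|\theta_0\|_Y/A\le\e_0$, so Theorem \ref{main} provides the global solution. Using \eqref{scat} at the times $0$ and $t$, we get
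\[
\|\tilde\theta(t)-U(t)\theta_0/A\|_{H^{150}}\le2C\e^2 .
\]
Multiplying by $A$ and returning to the original time gives the stated estimate. \qed

\section{Final comments}
1. The proof does not cover the stratified Boussinesq system of \cite{EW,JW}. That system has two families of waves drifting in opposite directions, so Lemma \ref{mono} does not apply to it. The cancellation used for the term $II$ in Section 3 also relies on the scalar structure of \eqref{sqg}.

2. Regularity along $S$ and $\Omega$ is used throughout. We make no claim for data that are small only in $H^s$.

3. The $H^{150}$ norm of our solutions stays bounded. We do not know whether the slow growth allowed for the highest norm really occurs.

\end{document}
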